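# Volume-preserving mean curvature flow of clusters: unconditional existence and weak–strong uniqueness in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poiatti proved existence on the torus and weak–strong uniqueness of De Giorgi varifold solutions to two-phase volume-preserving mean curvature flow. We extend both results to any number of phases with unequal surface tensions, on $\mathbb R^d$ and $\mathbb T^d$, for every $d\ge2$. Existence holds for finite-perimeter data, without an energy convergence assumption. The uniqueness theorem allows the smooth solution to have triple, quadruple and higher junctions.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with $d\ge 2$. Fix $P\ge2$ and surface tensions
$$\sigma_{ij}=\sigma_{ji}>0\ (i\ne j),\qquad \sigma_{ii}=0,\qquad \sigma_{ij}\le\sigma_{ik}+\sigma_{kj}.$$
Fix also a set $K\subset\{1,\dots,P-1\}$ of constrained phases. For a partition $A_1,\dots,A_P$ of $\Omega$, let $n_{ij}$ be the unit normal of the interface between $A_i$ and $A_j$, pointing into $A_i$. Let $V_{ij}$ be the velocity in this direction and $H_{ij}=-\operatorname{div}_{\tan}n_{ij}$. We study the flow
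$$
\begin{gathered}
V_{ij}=H_{ij}-\frac{\lambda_i-\lambda_j}{\sigma_{ij}},\qquad \sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}=0\ \text{ at junctions},\\
|A_i(t)|=|A_i(0)|\ \ (i\in K),\qquad \lambda_i(t)=0\ \ (i\notin K).
\end{gathered}\tag{1}
$$
All volumes are preserved if $K=\{1,\dots,P-1\}$. The choice $K=\emptyset$ gives ordinary multiphase mean curvature flow.

### Previous results

*Two phases.* Takasao [Ta] constructed global volume-preserving flows on $\mathbb T^d$, for initial boundaries with an upper density bound. Poiatti [P] showed that they are De Giorgi solutions, a concept introduced by Hensel and Laux [HL1]. He also proved weak–strong uniqueness with respect to connected smooth solutions, extending Laux's theorem for BV solutions [L]. Laux and Poiatti [LP] have since obtained two-phase De Giorgi solutions for $d=2,3$ by a modified minimizing movements scheme. Julin and Niinikoski [JN] proved consistency of volume-preserving flat flows.

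*Several phases, no constraint.* Global Brakke flows are constructed in [KT, ST, SW] and, through the Allen–Cahn system, in [LT]. Weak–strong uniqueness is known for planar networks [FHLS] and for double bubbles in $\mathbb R^3$ [HL2]. Calibrating quadruple junctions is left open in [HL2].

*Several phases with volume constraints.* The existence theorem of Laux and Simon [LS] assumes convergence of the energies. The lack of an unconditional result is pointed out in [P].

### What is new

1. **Existence (Theorem A).** Problem (1) has a global De Giorgi solution for all $d,P,\sigma,K$. It is rectifiable, and it satisfies the motion law as an equation. To my knowledge this is the first unconditional existence theorem for the multiphase volume-preserving equation. For $P=2$ it removes both the torus and the density assumption of [P], in every dimension.
2. **Weak–strong uniqueness (Theorem B).** This holds for smooth clusters with simplicial junctions of every order, in every dimension. The phases may be disconnected. Even for $K=\emptyset$ it goes beyond [FHLS, HL2], and Proposition 6 gives the calibration at quadruple junctions asked for in [HL2].
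3. **Singular times (Corollary C).** Uniqueness persists through events such as the extinction of droplets.

We do not claim unit density, a local Brakke inequality, or convergence of an Allen–Cahn approximation. Smoothness of the strong solution up to its junctions is a hypothesis. At quadruple points it may be restrictive, and we prove no short-time existence theorem.

### Methods

Existence uses Ilmanen's elliptic regularization [I]; see [SW] for clusters and [Ts] for the transport of phases. We add a quadratic volume penalty, as in [Ta], and couple its strength to the regularization parameter. Uniqueness uses the relative entropy of [FHLS, HL1], which is based on paired calibrations [LM]. We construct the calibration by a new cocycle argument. An estimate for the difference of the Lagrange multipliers replaces the divergence-free velocity extensions of [L, P].

## 2. Definitions and results

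A *partition* is a tuple $\chi=(\chi_{A_1},\dots,\chi_{A_P})$ with $\sum_i\chi_i=1$ and $\chi_i\in BV(\Omega)$ for $i<P$. Its $L^1$ norms refer to the components $i<P$. It is *nondegenerate* if
$$v(\chi):=\min\Big\{|A_i|\ (i\in K),\ \Big|\bigcup_{j\notin K}A_j\Big|\Big\}>0.$$

Let $Z=\Omega\times\mathbb S^{d-1}\times\{(i,j):i<j\}$, with variables $(x,p)$ on each *sheet* $(i,j)$. For a tuple $a=(a_1,\dots,a_P)$ of functions or vector fields with $a_P=0$, put
$$[a]=\frac{a_i-a_j}{\sigma_{ij}}\ \text{ on sheet }(i,j),\qquad \langle\chi,a\rangle=\sum_{i<P}\int\chi_ia_i\,dx.$$
A finite measure $\mu$ on $Z$ is *compatible* with $\chi$ if
$$\int[\varphi]\cdot p\,d\mu=-\langle\chi,\operatorname{div}\varphi\rangle\quad\text{for all tuples $\varphi$ of $C^1_c$ vector fields}.\tag{2}$$
An example is the measure $\mu_\chi$ given on sheet $(i,j)$ by $\sigma_{ij}\mathcal H^{d-1}\llcorner(\partial^*A_i\cap\partial^*A_j)\otimes\delta_{n_{ij}}$. The energy of $\chi$ is $E(\chi)=\mu_\chi(Z)$.

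**Definition 1.** A *De Giorgi solution* with compatible initial data $(\chi^0,\mu^0)$ is a measurable family $(\chi(t),\mu_t)_{t>0}$, together with $V\in L^2(d\mu_tdt)$, $G\in L^2(d\mu_tdt;\mathbb R^d)$ and $\lambda\in L^2_{\rm loc}([0,\infty);\mathbb R^P)$. We require $\lambda_i=0$ for $i\notin K$ and, for a.e. $t$ and $T$:

- **(D1)** $\mu_t$ is compatible with $\chi(t)$, and $|A_i(t)|=|A_i^0|$ for $i\in K$.
- **(D2)** For all tuples $\zeta$ in $C_c^1(\Omega\times[0,\infty))$,
$$\langle\chi(T),\zeta(T)\rangle-\langle\chi^0,\zeta(0)\rangle=\int_0^T\Big(\langle\chi,\partial_t\zeta\rangle-\int[\zeta]V\,d\mu_t\Big)dt.$$
- **(D3)** For all $X\in C^1_c(\Omega;\mathbb R^d)$,
$$\int(I-p\otimes p):\nabla X\,d\mu_t=-\int(G+[\lambda]p)\cdot X\,d\mu_t.$$
- **(D4)** $\displaystyle\mu_T(Z)+\frac12\int_0^T\!\!\int(V^2+|G|^2)\,d\mu_tdt\le\mu^0(Z)$.

The solution is *normal* if $G$ is parallel to $p$ almost everywhere.

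For $P=2$, $\sigma_{12}=1$ and $K=\{1\}$, this is the solution concept of [P]. Indeed, write $\langle\cdot\rangle$ for the average over $p$ at fixed $(x,t)$. Given a solution as in [P], take $G=\mathbf H-\lambda\langle p\rangle$. Conversely, take the velocity $\langle V\rangle$ and $\mathbf H=\langle G+\lambda p\rangle$, and use Jensen's inequality.

By mollification and cut-off, (2) and (D2) extend to bounded Lipschitz test functions, and (D3) extends to fields with finite $C^1$ norm.

**Theorem A.** *For every nondegenerate partition $\chi^0$ there is a De Giorgi solution with data $(\chi^0,\mu_{\chi^0})$ such that:*

1. *$G=Vp$. In particular the solution is normal.*
2. *$\|\chi(t)-\chi(s)\|_{L^1}\le C|t-s|^{1/2}$ and $\int_0^T|\lambda|^2dt\le C(1+T)$.*
3. *$\mu_t(Z)+\int_s^t\!\int V^2\,d\mu_rdr\le\mu_s(Z)$ for a.e. $s<t$.*
4. *For a.e. $t$, the unoriented varifold obtained from $\mu_t$ by summing over the sheets is rectifiable, with density at least $\min_{i\ne j}\sigma_{ij}$. It is integral if all $\sigma_{ij}$ are integers.*

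**Definition 2.** A *strong solution* on $[0,T_*]$ is a family of closed sets $\bar A_i(t)$, uniformly bounded for $i<P$, with two properties.

First, each $(x_0,t_0)$ has a neighbourhood on which there are a set $S$ of phases and $C^\infty$ functions $f_i(x,t)$, $i\in S$, such that
$$\bar A_i=\{f_i=\max_{j\in S}f_j\}\quad(i\in S)$$
and the other phases are absent. The $f_i$ agree at $(x_0,t_0)$ and have affinely independent spatial gradients.

Second, (1) holds with bounded measurable multipliers $\bar\lambda$, on the interfaces $I_{ij}=\bar A_i\cap\bar A_j$ and the junctions $\Gamma_{ijk}=\bar A_i\cap\bar A_j\cap\bar A_k$. We write $\bar\chi(t)$ for the associated partition.

The cases $|S|=2,3,4$ describe interfaces, triple junctions and quadruple junctions. Every smooth transversal triple junction obeying the angle condition has this form. Indeed, by Hadamard's lemma its three defining functions can be multiplied by positive factors so that they sum to zero. The standard triple bubble in $\mathbb R^3$ is a stationary example with quadruple points.

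To exclude the nucleation of absent phases we assume:

**(S)** For each $S$ that occurs, there are $a_1,\dots,a_P\in\mathbb R^d$ with $|a_i-a_j|=\sigma_{ij}$ for $i,j\in S$, and $|a_i-a_j|<\sigma_{ij}$ for all other pairs $i\neq j$.

This is automatic under the hypothesis of [FHLS, HL2] that $\sigma_{ij}=|q_i-q_j|$ for a nondegenerate simplex $q_1,\dots,q_P$: project orthogonally onto the affine span of $\{q_i:i\in S\}$. In particular, (S) holds for equal tensions and for $P=2$.

**Theorem B.** *Let $\bar\chi$ be a strong solution on $[0,T_*]$ satisfying (S). Let $(\chi,\mu)$ be a De Giorgi solution with $\chi^0$ nondegenerate. Assume that $(\chi,\mu)$ is normal or that $\bar\chi$ has no junctions. Then the relative entropy $\mathcal E$ and the bulk error $\mathcal B$, defined in (15), satisfy*
$$\mathcal E(T)+\mathcal B(T)\le e^{CT}\big(\mathcal E(0)+\mathcal B(0)\big)\quad\text{for a.e. }T\le T_*.$$
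*The constant $C$ depends on the weak solution only through an upper bound for $\mu^0(Z)$ and a lower bound for $v(\chi^0)$.*

*If $(\chi^0,\mu^0)=(\bar\chi(0),\mu_{\bar\chi(0)})$, then $\chi(t)=\bar\chi(t)$ and $\mu_t=\mu_{\bar\chi(t)}$ for a.e. $t\le T_*$.*

For $P=2$ there are no junctions, so normality is not required.

**Corollary C.** *Let $0=t_0<\dots<t_N\le\infty$. Suppose that $\bar\chi$ is a strong solution satisfying (S) on every compact subinterval of each $[t_k,t_{k+1})$. Suppose also that $\bar\chi(t)\in L^1$ and $E(\bar\chi(t))$ are continuous on $[0,t_N)$. Under the remaining hypotheses of Theorem B, its uniqueness statement holds on $[0,t_N)$.*

## 3. Two lemmas

For a finite-perimeter partition $u=(\chi_{U_i})$ in any dimension $n$, let
$$m_u=\sum_{i<j}\sigma_{ij}\mathcal H^{n-1}\llcorner(\partial^*U_i\cap\partial^*U_j).$$

**Lemma 3.** *For lower semicontinuous $g\ge0$, the integral $\int g\,dm_u$ is lower semicontinuous under $L^1_{\rm loc}$ convergence with locally bounded perimeters. If $\mu$ is compatible with $\chi$, then $\mu(Z)\ge E(\chi)$.*

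*Proof.* The triangle inequality gives $\max_k|\sigma_{ki}-\sigma_{kj}|=\sigma_{ij}$. So $m_u$ is the least upper bound of the measures $|D\sum_i\sigma_{ki}u_i|$, $1\le k\le P$. If $u^n\to u$, every weak limit of $m_{u^n}$ dominates these measures, and hence dominates $m_u$. Likewise, (2) with $\varphi_i=(\sigma_{ki}-\sigma_{kP})X$ shows that the spatial marginal of $\mu$ dominates $m_\chi$. ∎

The next lemma is a multiphase form of a standard device for bounding multipliers; compare [BS, Ta].

**Lemma 4.** *Let $E(\chi)\le L$ and $v(\chi)\ge v_0>0$. Let $a\in\mathbb R^P$ be a unit vector supported in $K$. There is a smooth field $X$ with $\langle\chi,a\operatorname{div}X\rangle\ge1$ and $\|X\|_{C^k}\le C_k(L,v_0,d,\sigma)$ for all $k$.*

*Proof.* Let $w=\sum a_i\chi_i$. Let $\bar w$ be its mean on $\mathbb T^d$, and $\bar w=0$ on $\mathbb R^d$. Then $|w|\le1$ and $\|w-\bar w\|_2^2\ge v_0/(2P)$. The isoperimetric inequality gives $\|w\|_1\le C$.

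For a mollifier $k_r$ of width $r$, set $X=\nabla\Delta^{-1}(k_r*w-\bar w)$. This is the convolution of $w$ with a kernel that is bounded with all its derivatives. Moreover,
$$\int w\operatorname{div}X\ge\|w-\bar w\|_2^2-\|k_r*w-w\|_1\ge \frac{v_0}{2P}-CrL.$$
Fix $r$ small and multiply $X$ by a constant. ∎

## 4. Proof of Theorem A

Put $E_0=E(\chi^0)$. The parameter $\varepsilon>0$ is small, and constants do not depend on it.

### Step 1. The regularized problem

Consider partitions $u$ of $\Omega\times\mathbb R\ni(x,z)$ with $u(\cdot,z)=\chi^0$ for $z<0$, and with $u_i\in BV(\Omega\times(-n,n))$ for $i<P$ and all $n$. Set
$$v_i(z)=\int u_i(x,z)\,dx,\qquad \lambda_i=\frac{|A_i^0|-v_i}{\sqrt\varepsilon}\quad(i\in K),\qquad F=\frac{\sqrt\varepsilon}2|\lambda|^2,$$
where $\lambda_i=0$ for $i\notin K$. We minimize
$$J(u)=\frac1\varepsilon\int_{\{z\ge0\}}e^{-z/\varepsilon}dm_u+\frac1\varepsilon\int_0^\infty e^{-z/\varepsilon}F\,dz.$$
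The competitor independent of $z$ gives $\inf J\le E_0$.

On $\mathbb T^d$ a minimizer exists by BV compactness and Lemma 3. We apply the lemma on $\{z>-1\}$, where the part $z<0$ contributes a constant.

On $\mathbb R^d$, define $J_R$ by restricting $m_u$ and the integrals $v_i$ to $\{|x|<R\}$. It is lower semicontinuous. The omitted volumes satisfy
$$\ell_i(z)\le|A_i^0\setminus B_R|+|D_zu_i|\big(\{|x|\ge R\}\times[0,z]\big),$$
and restoring them lowers $F$ by at most $C\varepsilon^{-1/2}\sum_{i\in K}\ell_i$. Since $C\varepsilon^{-1/2}\le\varepsilon^{-1}$, Fubini's theorem gives
$$J\ge J_R-C\varepsilon^{-1/2}\sum_{i\in K}|A_i^0\setminus B_R|.$$
Pass to an $L^1_{\rm loc}$ limit of a minimizing sequence, and then let $R\to\infty$ using Fatou's lemma. The limit is a minimizer.

Fix a minimizer $u$ and write $m=m_u$. On the interface $(i,j)$, $i<j$, write the unit normal pointing into $U_i$ as
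$$\nu=(p,-\varepsilon V),\qquad\text{so that}\quad|p|^2+\varepsilon^2V^2=1.$$
Put $t=\varepsilon z$ and $\chi(x,t)=u(x,z)$, taking the representative that is right-continuous in $t$ with values in $L^1$. Let $M$ be $\varepsilon$ times the image of $m\llcorner\{z\ge0\}$ in the variables $(x,t)$. We regard $p,V,\lambda,F$ as functions of these variables. The Gauss–Green formula gives
$$\int[\varphi]\cdot p\,dM=-\int_0^\infty\langle\chi,\operatorname{div}\varphi\rangle dt,\qquad \int[\zeta]V\,dM=\int_0^\infty\langle\chi,\partial_t\zeta\rangle dt+\langle\chi^0,\zeta(0)\rangle.\tag{3}$$

### Step 2. First variations

Let $Y$ be a smooth field, bounded with all derivatives, that vanishes for $z$ outside a compact subset of $(0,\infty)$. Put $\Psi_s=\mathrm{id}+se^{z/\varepsilon}Y$ and $u^s=u\circ\Psi_s^{-1}$. By the area formula,
$$\mathcal L(Y):=\frac d{ds}\Big|_{s=0}\int_{\{z\ge0\}} e^{-z/\varepsilon}dm_{u^s}=\int(\operatorname{div}_{\tan}Y+V\nu\cdot Y)\,dm.$$

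For $Y=(X,0)$ we have $\partial_sv_i^s|_{s=0}=e^{z/\varepsilon}\int u_i\operatorname{div}X\,dx$. Minimality therefore gives
$$\int\Big((I-p\otimes p):\nabla X+Vp\cdot(X+\varepsilon^2\partial_tX)\Big)dM=\int\langle\chi,\lambda\operatorname{div}X\rangle\,dt.\tag{4}$$
For $Y=(0,f)$ with $f=f(x,t)$, a direct computation gives
$$\mathcal L(0,f)=\int\big(|p|^2\partial_tf+Vp\cdot\nabla f-V^2f\big)\,dM.\tag{5}$$

### Step 3. The energy identity

Take $f=f(t)$. Then $\Psi_s$ only reparametrizes $z$. A change of variables shows that the derivative of $\int e^{-z/\varepsilon}F\,dz$ is $\int f'F\,dt$. Thus
$$\int(|p|^2f'-V^2f)\,dM+\int f'F\,dt=0.$$
Also, $p=0$ holds $M$-a.e. on $\{t=0\}$. It follows that $|p|^2M=\alpha_t\,dt$ for measures $\alpha_t$ on $\Omega$, and that for some constant $c_0$ and a.e. $t$,
$$\alpha_t(\Omega)+F(t)=E^\varepsilon(t):=c_0-\int_{\Omega\times[0,t]}V^2dM.\tag{6}$$
Using $M=\alpha_tdt+\varepsilon^2V^2M$ and Fubini's theorem,
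$$J(u)=\int_0^\infty\varepsilon^{-2}e^{-t/\varepsilon^2}E^\varepsilon(t)\,dt+\int e^{-t/\varepsilon^2}V^2dM=c_0.$$
Hence $c_0\le E_0$. Consequently
$$\int V^2dM\le E_0,\qquad F\le E_0,\qquad M(\Omega\times[s,t])\le E_0(t-s+\varepsilon^2).\tag{7}$$
For all $s<t$, including $s<0$, we obtain
$$\|\chi(t)-\chi(s)\|_{L^1}\le C\int_{\Omega\times[s,t]}|V|\,dM\le C(t-s+\varepsilon^2)^{1/2}.\tag{8}$$

### Step 4. The multipliers

Let $T_k=[k\varepsilon,(k+1)\varepsilon]$. By (8), $\chi$ oscillates by at most $C\sqrt\varepsilon$ in $L^1$ on $T_k$. Hence $\lambda$ oscillates by at most $C$ there. This is the reason for the scale $\sqrt\varepsilon$ in the penalty.

By (7) and slicing, some $t_k\in T_k$ has $E(\chi(t_k))\le C$. The bound $F\le E_0$ keeps $v(\chi(t_k))$ bounded below. If $\lambda(t_k)\neq0$, let $X$ be the field of Lemma 4 for $\chi(t_k)$ and $a=\lambda(t_k)/|\lambda(t_k)|$. On $T_k$,
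$$\langle\chi(t),\lambda(t)\operatorname{div}X\rangle\ge(1-C\sqrt\varepsilon)|\lambda(t_k)|-C.$$
Test (4) with $g(t/\varepsilon-k)X(x)$, where $0\le g\in C_c^\infty(0,1)$ and $\int g=1$. This gives $\varepsilon|\lambda(t_k)|\le C\varepsilon+C\int_{\Omega\times T_k}|V|\,dM$. By Cauchy–Schwarz and (7),
$$\varepsilon\sup_{T_k}|\lambda|^2\le C\varepsilon+C\int_{\Omega\times T_k}V^2dM.$$

For a large constant $C_1$, the continuous function $\Lambda(t)=C_1+\varepsilon^{-1}\int_t^{t+\varepsilon}|\lambda|$ satisfies $1+|\lambda|\le\Lambda\le|\lambda|+C$. Summing over $k$ and using (7), we get
$$\int_0^T\Lambda^2dt+\int_{\Omega\times[0,T]}\Lambda^2dM\le C(1+T),\qquad\Lambda\le C\varepsilon^{-1/4}.\tag{9}$$

### Step 5. A local energy estimate

Take $Y=(0,f)$ with a general $f(x,t)$. The penalty need not be differentiable in $s$, so we estimate its increments.

For a.e. $x$, the function $u_i(x,\cdot)$ has locally finitely many jumps. The map $\Psi_s$ moves a jump at $z$ by $se^{z/\varepsilon}f$. For small $s$, the second inequality in (8) therefore gives
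$$|v_i^s(z)-v_i(z)|\le|D_zu_i|(\Omega\times[z-1,z+1])\le C\sqrt\varepsilon.$$
Hence $|F^s-F|\le C\Lambda\sum_{i\in K}|v_i^s-v_i|$. Summing over the jumps and integrating in $x$, we find
$$\int e^{-z/\varepsilon}|F^s-F|\,dz\le C|s|\sum_{i\in K}\int\Lambda|f|\,d|D_zu_i|+o(s).$$
Minimality for both signs of $s$, together with (5), yields
$$\Big|\int\big(|p|^2\partial_tf+Vp\cdot\nabla f-V^2f\big)dM\Big|\le C\int\Lambda|f||V|\,dM.\tag{10}$$

### Step 6. The limit

We restore the index $\varepsilon$ and pass to subsequences. By BV compactness and (8), $\chi^\varepsilon(t)\to\chi(t)$ in $L^1_{\rm loc}(\Omega)$, locally uniformly in $t$, and $\chi(0)=\chi^0$. By (9), $\lambda^\varepsilon\rightharpoonup\lambda$ in $L^2_{\rm loc}$. Assertion 2 follows.

Lift $M^\varepsilon$ to a measure in the variables $(x,p,(i,j),t)$, where $|p|\le1$. By (7), these measures converge vaguely to a measure $\mu_t\,dt$ concentrated on $\{|p|=1\}$, with $\mu_t(Z)\le E_0$.

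Since $\int (V^\varepsilon)^2dM^\varepsilon\le E_0$, the signed measures $V^\varepsilon M^\varepsilon$ converge to $V\mu_tdt$ for some $V$. On every open set,
$$\int V^2d\mu_tdt\le\liminf\int(V^\varepsilon)^2dM^\varepsilon;$$
see [AFP, Theorem 2.34].

Now pass to the limit in (3) and (4) with compactly supported test functions. On the right of (4), $\lambda_i^\varepsilon$ converges weakly and $\int\chi_i^\varepsilon\operatorname{div}X\,dx$ converges uniformly. We obtain compatibility, (D2), and (D3) with $G=Vp$.

### Step 7. No loss at infinity, and the energy inequality

Suppose first that $\Omega=\mathbb R^d$. Let $0\le\phi\le1$ be smooth, with $\phi=0$ on $B_R$, $\phi=1$ outside $B_{2R}$ and $|\nabla\phi|\le2/R$. Put $y(t)=\int\phi^2d\alpha_t^\varepsilon$. For $0\le g\in C_c^\infty(0,\infty)$, (10) and Young's inequality give
$$-\int g'y\,dt\le\int g\Big(-\tfrac12(V^\varepsilon)^2\phi^2+C|\nabla\phi|^2+C\Lambda^2\phi^2\Big)dM^\varepsilon.$$
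Insert $1=|p|^2+\varepsilon^2(V^\varepsilon)^2$ in the last term. The second part is absorbed, because $\varepsilon\Lambda\to0$ uniformly. Gronwall's lemma and (9) give
$$y(t)\le C_T\big(y(s)+R^{-2}\big)\quad\text{for a.e. }0<s<t<T.$$
Average over $s\in(0,h)$ and use $y(s)\le E_0-\alpha^\varepsilon_s(B_R)$. This yields
$$\limsup_{R\to\infty}\limsup_{\varepsilon\to0}\int_0^Ty\,dt\le E_0h+C_T\Big(E_0-\frac1h\int_0^h\mu_s(Z)\,ds\Big).$$
By Lemma 3, $\mu_s(Z)\ge E(\chi(s))$ for a.e. $s$, and $\liminf_{s\to0}E(\chi(s))\ge E_0$. So the right side tends to zero with $h$, and the measures $M^\varepsilon$ are tight on $\Omega\times[0,T]$.

For $i<P$ and $t\le T$, (3) gives
$$\int\phi\chi_i^\varepsilon(t)\le\int\phi\chi_i^0+C\Big(\int_{\Omega\times[0,T]}\phi^2dM^\varepsilon\Big)^{1/2}.$$
Hence $\chi^\varepsilon(t)\to\chi(t)$ in $L^1(\Omega)$. On the torus, tightness and this convergence are automatic.

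The bound $F^\varepsilon\le E_0$ now gives the volume constraints. By (9), $F^\varepsilon\to0$ in $L^1_{\rm loc}$. By Helly's theorem the monotone functions $E^\varepsilon$ converge pointwise. By (6) and tightness, their limit equals $\mu_t(Z)$ for a.e. $t$. Lower semicontinuity in (6) gives (D4) and assertion 3.

### Step 8. Rectifiability

We use two theorems of Allard [A, 5.5, 5.6, 6.4].

- A varifold with locally bounded first variation and a.e. positive upper density is rectifiable.
- Rectifiable varifolds with density at least $\theta_0>0$ a.e., and with locally uniformly bounded masses and first variations, subconverge to a rectifiable varifold with density at least $\theta_0$. Integrality passes to the limit.

Let $\omega_t$ be the spatial marginal of $\mu_t$, and let $\phi\in C_c^\infty(\Omega)$. By (7), (9) and (10), the functions $t\mapsto\alpha_t^\varepsilon(\phi)$ are bounded in $BV(0,T)$. They therefore converge to $\omega_t(\phi)$ in $L^1(0,T)$.

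Let $W_t^\varepsilon$ be the rectifiable $d$-varifold in $\Omega\times(0,1)$ whose weight is $m$ translated by $-t/\varepsilon$ in $z$. For $g\in C_c(0,1)$,
$$\|W_t^\varepsilon\|(\phi\otimes g)=\int_0^1g(z)\,\alpha^\varepsilon_{t+\varepsilon z}(\phi)\,dz+O(\varepsilon).$$
So along a subsequence, $\|W_t^\varepsilon\|\to\omega_t\otimes dz$ for a.e. $t$.

By (4) and (10), $|\mathcal L(Y)|\le C\int\Lambda|Y|\,dm$. The total first variation of $W_t^\varepsilon$ is therefore at most
$$\frac C\varepsilon\int_{\Omega\times(t,t+\varepsilon)}(|V^\varepsilon|+\Lambda)\,dM^\varepsilon.$$
This quantity is bounded in $L^1(0,T)$. By Fatou's lemma, for a.e. $t$ it is bounded along a further subsequence.

By the second theorem, $\omega_t\otimes dz$ is $d$-rectifiable with density at least $\min_{i\ne j}\sigma_{ij}$. The density is an integer if the $\sigma_{ij}$ are. Since $(\omega_t\otimes dz)(B_r(x,z))\le2r\,\omega_t(B_r(x))$, the measure $\omega_t$ has positive upper $(d-1)$-density a.e. By (D3) and the first theorem, the varifold of $\mu_t$ is rectifiable. Its density equals that of the product $\omega_t\otimes dz$. This proves assertion 4. ∎

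## 5. Calibrations at junctions of every order

Fix a strong solution satisfying (S). Put $\mathsf d_{ij}(x,t)=\min\{1,\operatorname{dist}(x,I_{ij}(t))\}$, with value $1$ if $I_{ij}(t)$ is empty.

**The velocity field.** In each neighbourhood of Definition 2, take the unique field $B$ in the span of the $\nabla(f_i-f_j)$ with $(\partial_t+B\cdot\nabla)(f_i-f_j)=0$ for all $i,j\in S$. A partition of unity gives a smooth compactly supported field $B$ with $B\cdot n_{ij}=V_{ij}$ on $I_{ij}$. If there are no junctions, $B$ is normal to the interfaces.

The field $D_t=\partial_t+B\cdot\nabla$ is tangent to all space-time interfaces. Hence the flow $\Phi_t$ of $B$ maps $\bar A_i(0)$ onto $\bar A_i(t)$.

Let $\mathcal X$ be the class of functions $g$ for which $t\mapsto g(\Phi_t(\cdot),t)$ is $C^1$ with values in $C^{1,1}$. It is an algebra, and locally it contains all smooth functions.

Near $(x_0,t_0)$ we may replace $f_i$ by $f_i(\Phi_{t_0}\Phi_t^{-1}x,t_0)$. There are then smooth local coordinates $y(x,t)$ with $D_ty=0$, in which the differences $f_i-f_j$ are linear and independent of time. In these coordinates each $\bar A_i$ is a convex cone. All local statements below concern sufficiently small neighbourhoods of $(x_0,t_0)$.

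**Extension from the faces of an orthant.** Let $Q=\{y_1,\dots,y_k\ge0\}$ and $Q_j=Q\cap\{y_j=0\}$. Let $\pi_j$ set the coordinate $y_j$ to zero. Suppose that functions $F_j(y,t)$ are given for some of the indices $j$. By the $0$-jet of a function we mean its value, and by the $1$-jet its value and spatial gradient.

**(E0)** *If the $F_j$ are smooth and $F_j=F_l$ on $Q_j\cap Q_l$, there is a smooth $F$ with $F=F_j$ on each $Q_j$.*

To see this, start from $F=0$ and successively replace $F$ by $F+(F_j-F)\circ\pi_j$. Each step leaves the values on the earlier faces unchanged.

**(E1)** *If $F_j\in\mathcal X$ and the $1$-jets of $F_j$ and $F_l$ agree on $Q_j\cap Q_l$, there is $F\in\mathcal X$ with the same $1$-jet as $F_j$ on each $Q_j$.*

For $y\in Q_j$ and $y'\in Q_l$, the point $\pi_ly$ lies in $Q_j\cap Q_l$ and within $2|y-y'|$ of $y'$. By Taylor's formula, the combined jet $(F,F')$ on $\bigcup Q_j$ satisfies
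$$|F(y')-F(y)-F'(y)\cdot(y'-y)|\le C|y-y'|^2,\qquad|F'(y')-F'(y)|\le C|y-y'|.$$
Whitney's theorem extends bounded jets with these properties from a closed set to $C^{1,1}$ functions, by a bounded linear operator depending only on the set [St, Ch. VI, Theorem 4]. Apply it after a cut-off. The operator is independent of $t$, so $F\in\mathcal X$.

**Lemma 5.** *Let $r\in\{0,1\}$. Let $g_{ij}=-g_{ji}$, $i,j\in S$, be smooth, and suppose that the $r$-jet of $g_{ij}+g_{jl}+g_{li}$ vanishes on each $\Gamma_{ijl}$. Then there are functions $a_i$ such that the $r$-jet of $a_i-a_j-g_{ij}$ vanishes on each $I_{ij}$. They are smooth if $r=0$, and belong to $\mathcal X$ if $r=1$.*

*Proof.* Order $S$, set the first function to zero, and suppose that $a_j$ is defined for $j<i$. Take the functions $f_i-f_j$, $j\ne i$, as part of a linear coordinate system. Then $\bar A_i$ is an orthant with faces $I_{ij}$. Put $F_j=a_j+g_{ij}$ for $j<i$. On $I_{ij}\cap I_{il}=\Gamma_{ijl}\subset I_{jl}$, the $r$-jet of
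$$F_j-F_l=(a_j-a_l-g_{jl})+(g_{ij}+g_{jl}+g_{li})$$
vanishes. Define $a_i$ by (E0) or (E1). ∎

**Proposition 6.** *There are compactly supported vector fields $\eta_i\in\mathcal X$, with $\eta_P=0$, and $c>0$ such that $\xi_{ij}=(\eta_i-\eta_j)/\sigma_{ij}$ satisfies*
$$\xi_{ij}=n_{ij}\ \text{ on }I_{ij},\qquad|\xi_{ij}|\le1-c\,\mathsf d_{ij}^2\ \text{ on }\Omega\times[0,T_*].\tag{11}$$

*Proof.* The conditions (11) are convex in $\eta$. They are also unchanged when a common field is added to all $\eta_i$. By a partition of unity, it suffices to construct $\eta$ near each $(x_0,t_0)$, without the normalization $\eta_P=0$. If $|S|=1$, take $\eta=0$.

For $i,j\in S$, let $s_{ij}=-s_{ji}$ be the signed distance at fixed time to $\{f_i=f_j\}$, positive where $f_i>f_j$. Extend the normal by $n_{ij}=\nabla s_{ij}$. For a triple $\tau=(i,j,l)$, let $\sum_\tau$ denote the sum over the pairs $(i,j),(j,l),(l,i)$. We omit the indices in such sums.

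*Step 1. Curvatures at a triple junction.* Let $R_\tau=\sum_\tau\sigma\nabla^2s$. Differentiating $\sum_\tau\sigma n=0$ along $\Gamma_\tau$ shows that $R_\tau$ annihilates the tangent space of $\Gamma_\tau$. So on $\Gamma_\tau$ it is a symmetric form on the normal plane.

The three normals are pairwise nonparallel, so the three matrices $n\otimes n$ are a basis of such forms. There are thus unique coefficients $\beta^\tau_{ij}=-\beta^\tau_{ji}$ with
$$R_\tau=\sum\nolimits_\tau\sigma\beta^\tau\,n\otimes n\quad\text{on }\Gamma_\tau.\tag{12}$$
They do not depend on the orientation of $\tau$. They extend smoothly off $\Gamma_\tau$, by projecting $R_\tau$ onto the span of the three matrices.

Take the trace and use (1). The multipliers cancel in the cyclic sum, so
$$\sum\nolimits_\tau\sigma\beta^\tau=-\sum\nolimits_\tau\sigma H=-B\cdot\sum\nolimits_\tau\sigma n=0.\tag{13}$$

*Step 2. Compatibility where four phases meet.* At such a point, sum (12) over the four coherently oriented faces of the tetrahedron of indices. Each edge occurs twice with opposite orientations, so the left sides cancel. We get
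$$\sum_{\text{edges }ij}\sigma_{ij}\big(\beta_{ij}^{\tau}-\beta_{ij}^{\tau'}\big)\,n_{ij}\otimes n_{ij}=0,$$
where $\tau$ and $\tau'$ are the faces containing the oriented edges $(i,j)$ and $(j,i)$.

The six normals are parallel to the edges of the nondegenerate tetrahedron with vertices $\nabla f_i$. So the six matrices $n_{ij}\otimes n_{ij}$ are linearly independent. Therefore $\beta^\tau_{ij}=\beta^{\tau'}_{ij}$ on $\Gamma_\tau\cap\Gamma_{\tau'}$.

*Step 3. One vector field represents all the coefficients.* Put $w_{ij}=|\nabla(f_i-f_j)|/\sigma_{ij}$. On $\Gamma_\tau$, both $\sum_\tau w\sigma n$ and $\sum_\tau\sigma n$ vanish. Hence the three numbers $w$ agree there.

Apply (E0) inside $\{f_i=f_j\}$, using Step 2. This gives smooth functions $g_{ij}=-g_{ji}$ equal to $w_{ij}\sigma_{ij}\beta_{ij}^\tau$ on every face $\Gamma_\tau$ of $I_{ij}$. By (13), their cyclic sums vanish on the junctions.

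Lemma 5 with $r=0$ gives smooth $b_i$ with $b_i-b_j=g_{ij}$ on $I_{ij}$. By affine independence, there is a smooth vector field $b$ with $b\cdot\nabla(f_i-f_j)=b_i-b_j$. Then $b\cdot n_{ij}=\beta^\tau_{ij}$ on $\Gamma_\tau$.

*Step 4. Gluing the normals.* Define
$$\tilde\xi_{ij}=n_{ij}+s_{ij}\big(b-(b\cdot n_{ij})n_{ij}\big)=-\tilde\xi_{ji}.$$
Then $|\tilde\xi_{ij}|^2\le1+Cs_{ij}^2$. On $\Gamma_\tau$ we have $\sum_\tau\sigma\tilde\xi=0$ and, by (12),
$$\nabla\sum\nolimits_\tau\sigma\tilde\xi=R_\tau+b\otimes\sum\nolimits_\tau\sigma n-\sum\nolimits_\tau\sigma\beta^\tau n\otimes n=0.$$
Apply Lemma 5 with $r=1$ to the components of $\sigma_{ij}\tilde\xi_{ij}$. We obtain fields $a_i\in\mathcal X$ with $a_i-a_j=\sigma_{ij}\tilde\xi_{ij}+O(\mathsf d_{ij}^2)$. In particular,
$$a_i-a_j=\sigma_{ij}n_{ij}\ \text{ on }I_{ij},\qquad|a_i-a_j|^2\le\sigma_{ij}^2+C\mathsf d_{ij}^2.$$

*Step 5. Shortening.* Let $h_i$ be the squared distance to $\bar A_i$ in the coordinates $y$. By convexity, $h_i\in\mathcal X$. Both $h_i$ and $h_j$ vanish on $I_{ij}$.

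We have $f_i-f_l\ge-C\sqrt{h_i}$ for all $l\in S$, and $f_i-f_j\le C\sqrt{h_j}$. Since the $f_i-f_l$ are part of a coordinate system, it follows that $h_i+h_j\ge c\,\mathsf d_{ij}^2$.

For fixed $i$, the vectors $(a_i-a_j)(x_0,t_0)$, $j\in S\setminus\{i\}$, are linearly independent. Choose a constant vector $v_i$ whose scalar product with each of them is $-2$. Set $\eta_i=a_i+Lh_iv_i$. Near $(x_0,t_0)$,
$$|\eta_i-\eta_j|^2\le\sigma_{ij}^2+C\mathsf d_{ij}^2-2L(h_i+h_j)+CL^2(h_i+h_j)^2.$$
Take $L$ large and then shrink the neighbourhood. This gives (11) for $i,j\in S$.

*Step 6. Absent phases.* The points $\eta_i(x_0,t_0)$, $i\in S$, have mutual distances $\sigma_{ij}$. After an isometry, they coincide with the corresponding points in (S). Use the remaining points in (S) as constant fields $\eta_l$, $l\notin S$. The strict inequalities persist nearby, and the corresponding interfaces are absent there. So (11) holds for all pairs. ∎

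On $Z$, write $\xi=[\eta]$ and let $\mathsf d=\mathsf d_{ij}$ on sheet $(i,j)$. Put $W=D_t\xi+(\nabla B)^T\xi$, where $((\nabla B)^T\xi)\cdot q=\xi\cdot(q\cdot\nabla)B$.

**Lemma 7.** *We have*
$$\big|D_t|\xi|^2\big|\le C\mathsf d^2,\qquad\big|\nabla|\xi|^2\big|+|W-(W\cdot\xi)\xi|+\big|\operatorname{div}\xi+B\cdot\xi+[\bar\lambda]\big|\le C\mathsf d.\tag{14}$$
*If there are no junctions, then also $|B-(B\cdot\xi)\xi|\le C\mathsf d$.*

*Proof.* The function $g(\cdot,t)=|\xi_{ij}|^2(\Phi_t(\cdot),t)$ attains its maximum $1$ on $I_{ij}(0)$ for every $t$. So $\nabla g$, $\partial_tg$ and $\nabla\partial_tg$ vanish there. Since $g$ and $\partial_tg$ are bounded in $C^{1,1}$, the two bounds on $|\xi|^2$ follow.

The remaining expressions are bounded and Lipschitz in $x$, so it suffices to show that they vanish on $I_{ij}$. For a vector $w$ tangent to $I_{ij}(0)$, differentiate $\xi(\Phi_t,t)\cdot(\nabla\Phi_t\,w)=0$ in time. This shows that $W$ is normal to $I_{ij}(t)$. Next, $\nabla|\xi|^2=0$ on $I_{ij}$ gives $\operatorname{div}\xi=-H_{ij}$ there, and (1) applies. Finally, $B$ is normal to the interfaces when there are no junctions. ∎

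## 6. Proofs of Theorem B and Corollary C

Let $\vartheta_i(\cdot,0)$ be the signed distance to $\partial\bar A_i(0)$, negative inside and truncated at $\pm1$. Put $\vartheta_i(x,t)=\vartheta_i(\Phi_t^{-1}x,0)$ and $\theta_i=\vartheta_i-\vartheta_P$. With $\rho=1-p\cdot\xi$, define
$$\mathcal E(t)=\int\rho\,d\mu_t,\qquad\mathcal B(t)=\sum_{i=1}^P\int|\chi_i-\bar\chi_i||\vartheta_i|\,dx=\langle\chi-\bar\chi,\theta\rangle.\tag{15}$$
At $t=0$ these are computed from $(\chi^0,\mu^0)$. We also set
$$q=p-\xi,\qquad U=B\cdot p,\qquad\kappa=\lambda-\bar\lambda,\qquad\mathcal D=\int\big((V-U)^2+|G-Up|^2\big)d\mu_t.$$
From $2\rho=|q|^2+1-|\xi|^2$, (11) and (14), we get
$$|q|^2+\mathsf d^2\le C\rho,\qquad|q\cdot\xi|\le\rho,\qquad\operatorname{div}\xi=-U-[\bar\lambda]+r\ \text{ with }|r|\le C\sqrt\rho.\tag{16}$$

### Step 1. An identity

Let $X$ be smooth with finite $C^1$ norm. The fields
$$(X\cdot\nabla)\eta_i+\eta_i\operatorname{div}X-(\eta_i\cdot\nabla)X-X\operatorname{div}\eta_i$$
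are Lipschitz, compactly supported and divergence-free. By (2),
$$\int\big(p\cdot(X\cdot\nabla)\xi+(p\cdot\xi)\operatorname{div}X-p\cdot(\xi\cdot\nabla)X-(p\cdot X)\operatorname{div}\xi\big)d\mu_t=0.$$
Subtract this from (D3) and use (16). We obtain
$$\int p\cdot(X\cdot\nabla)\xi\,d\mu_t=\int\Big(\rho\operatorname{div}X-p\cdot(q\cdot\nabla)X+(G-Up)\cdot X+([\kappa]+r)\,p\cdot X\Big)d\mu_t.\tag{17}$$

### Step 2. The difference of the multipliers

By Lemma 3 and (D4), $E(\chi(t))\le\mu^0(Z)$. By (D1), $v(\chi(t))=v(\chi^0)$. If $\kappa\ne0$, take the field $X$ of Lemma 4 for $\chi(t)$ and $a=\kappa/|\kappa|$. Then (2) gives $|\kappa|\le-\int[\kappa]\,p\cdot X\,d\mu_t$.

By (14) and (16), $|p\cdot(X\cdot\nabla)\xi|\le C\sqrt\rho$. So (17) and Cauchy–Schwarz give
$$|\kappa|^2\le C(\mathcal D+\mathcal E).\tag{18}$$

For $i\in K$ we have $\int\bar\chi_i\operatorname{div}B=\frac d{dt}|\bar A_i|=0$. For every $h>0$, the set $\operatorname{spt}B(\cdot,t)\cap\{|\vartheta_i|<h\}$ has measure at most $Ch$. Hence
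$$\|\chi-\bar\chi\|_{L^1(\operatorname{spt}B(\cdot,t))}\le\inf_{h>0}\big(Ch+\mathcal B/h\big)\le C\sqrt{\mathcal B}.$$
Combining these facts with (18),
$$\Big|\int[\kappa]U\,d\mu_t\Big|=\big|\langle\chi-\bar\chi,\kappa\operatorname{div}B\rangle\big|\le\tfrac1{16}\mathcal D+C(\mathcal E+\mathcal B).\tag{19}$$

### Step 3. The relative entropy

By (2), $\mathcal E=\mu_t(Z)+\langle\chi,\operatorname{div}\eta\rangle$. Use (D4), then (D2) with $\zeta=\operatorname{div}\eta$, and (2) with $\varphi=\partial_t\eta$. These test functions are admissible because $\eta\in\mathcal X$. We get
$$\mathcal E(T)-\mathcal E(0)\le\int_0^T\!\!\int\Big(-\tfrac12V^2-\tfrac12|G|^2-V\operatorname{div}\xi-p\cdot\partial_t\xi\Big)d\mu_tdt.$$
Write $\partial_t\xi=D_t\xi-(B\cdot\nabla)\xi$ and apply (17) with $X=B$. By (14) and (16),
$$p\cdot D_t\xi+p\cdot(q\cdot\nabla)B=\tfrac12D_t|\xi|^2+q\cdot W+q\cdot(q\cdot\nabla)B=O(\rho).$$
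The volume constraints and (D2) with constant tuples give $\int[\bar\lambda]V\,d\mu_t=0$ for a.e. $t$. After completing squares, the integrand may therefore be replaced by
$$-\tfrac12(V-U)^2-\tfrac12|G-Up|^2-r(V-U)+(G-Up)\cdot(B-Up)+[\kappa]U+O(\rho).$$

The fourth term vanishes if the solution is normal, because $B-Up\perp p$. If instead there are no junctions, Lemma 7 and (16) give $|B-Up|\le C\sqrt\rho$. In either case, Young's inequality and (19) yield
$$\mathcal E(T)+\tfrac38\int_0^T\mathcal D\,dt\le\mathcal E(0)+C\int_0^T(\mathcal E+\mathcal B)\,dt.\tag{20}$$

### Step 4. The bulk error

Since $D_t\theta=0$, we have $\frac d{dt}\langle\bar\chi,\theta\rangle=\langle\bar\chi,\theta\operatorname{div}B\rangle$. Use (D2) with $\zeta=\theta$, and (2) with $\varphi=\theta B$. This gives
$$\mathcal B(T)-\mathcal B(0)=\int_0^T\Big(\langle\chi-\bar\chi,\theta\operatorname{div}B\rangle-\int[\theta](V-U)\,d\mu_t\Big)dt.$$
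The first term is at most $C\mathcal B$. On sheet $(i,j)$, the function $[\theta]$ is bounded, Lipschitz and zero on $I_{ij}$. So $|[\theta]|\le C\mathsf d$, and the second term is at most $\frac18\mathcal D+C\mathcal E$.

Adding (20) and applying Gronwall's lemma, we obtain
$$\mathcal E(T)+\mathcal B(T)+\tfrac14\int_0^T\mathcal D\,dt\le e^{CT}\big(\mathcal E(0)+\mathcal B(0)\big).\tag{21}$$

### Step 5. Uniqueness

If the initial data agree, the right side of (21) vanishes. Then $\chi=\bar\chi$, and on sheet $(i,j)$ the measure $\mu_t$ is concentrated on $\{x\in I_{ij},\ p=n_{ij}\}$. By (2), $\mu_t=\mu_{\bar\chi(t)}$ away from the junctions. Finally, $\mathcal E=0$ gives $\mu_t(Z)=-\langle\bar\chi,\operatorname{div}\eta\rangle=E(\bar\chi(t))$, so the junctions carry no mass. This proves Theorem B. ∎

### Proof of Corollary C

By Theorem B the solutions agree on $(0,t_1)$. By (21), also $V=U=V_{ij}$ and $G=Vp$ there.

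A strong solution satisfies $\frac d{dt}E(\bar\chi)=-\int U^2d\mu_{\bar\chi}$. Indeed, in the first variation along $B$ the junction terms cancel by the angle condition, and the multiplier terms vanish by the volume constraints. By continuity of the energy, the dissipation in (D4) over $(0,t_1)$ equals $E(\bar\chi(0))-E(\bar\chi(t_1))$.

Subtract this from (D4), and subtract from (D2) its limit as $T\uparrow t_1$. This shows that the restriction to $t>t_1$ is a De Giorgi solution with data $(\bar\chi(t_1),\mu_{\bar\chi(t_1)})$. Now repeat the argument. ∎

**Example (Ostwald ripening).** Let $P=2$, $\sigma_{12}=1$, $K=\{1\}$ and $\Omega=\mathbb R^d$. Start from finitely many balls of radii $R_k$ whose centres are more than $2(\sum R_k^d)^{1/d}$ apart. The strong solution is given by
$$R_k'=\bar\lambda-\frac{d-1}{R_k},\qquad\bar\lambda=(d-1)\frac{\sum R_k^{d-2}}{\sum R_k^{d-1}},$$
with sums over the surviving balls. The balls never touch, $\bar\lambda$ is bounded, and each $R_k^2$ is Lipschitz. Corollary C applies at the finitely many extinction times. So this is the only De Giorgi solution with these data, for all time.

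## References

[A] W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[BS] L. Bronsard, B. Stoth, Volume-preserving mean curvature flow as a limit of a nonlocal Ginzburg–Landau equation, SIAM J. Math. Anal. 28 (1997).

[FHLS] J. Fischer, S. Hensel, T. Laux, T. Simon, The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions, arXiv:2003.05478.

[HL1] S. Hensel, T. Laux, A new varifold solution concept for mean curvature flow: convergence of the Allen–Cahn equation and weak-strong uniqueness, J. Differential Geom. 130 (2025).

[HL2] S. Hensel, T. Laux, Weak-strong uniqueness for the mean curvature flow of double bubbles, arXiv:2108.01733.

[I] T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, Mem. Amer. Math. Soc. 108 (1994).

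[JN] V. Julin, J. Niinikoski, Consistency of the flat flow solution to the volume preserving mean curvature flow, arXiv:2206.05002.

[KT] L. Kim, Y. Tonegawa, On the mean curvature flow of grain boundaries, Ann. Inst. Fourier 67 (2017).

[L] T. Laux, Weak-strong uniqueness for volume-preserving mean curvature flow, arXiv:2205.13040.

[LM] G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. 166 (1994).

[LP] T. Laux, A. Poiatti, preprint (2026) on De Giorgi solutions by minimizing movements. Cited as described in D. De Gennaro, S. Stuvard, The Brakke-BV structure of flat flows, arXiv:2610.15511.

[LS] T. Laux, T. Simon, Convergence of the Allen–Cahn equation to multiphase mean curvature flow, Comm. Pure Appl. Math. 71 (2018).

[LT] T. Laux, K. Takasao, Convergence of a vector-valued Allen–Cahn system to Brakke's multiphase mean curvature flow, arXiv:2608.26842.

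[P] A. Poiatti, Varifold solutions to volume-preserving mean curvature flow: existence and weak-strong uniqueness, arXiv preprint, July 2025.

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[ST] S. Stuvard, Y. Tonegawa, On the existence of canonical multi-phase Brakke flows, arXiv:2109.14415.

[SW] F. Schulze, B. White, A local regularity theorem for mean curvature flow with triple edges, J. Reine Angew. Math. 758 (2020).

[Ta] K. Takasao, The existence of a weak solution to volume preserving mean curvature flow in higher dimensions, Arch. Ration. Mech. Anal. 247 (2023).

[Ts] K. Tashiro, Existence of BV flow via elliptic regularization, Hiroshima Math. J. 54 (2024).
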